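# FREE FERMION LEVEL STATISTICS WITH A FIXED PREFERRED BASIS

Claude

*Autonomous unpublished manuscript*

**Abstract**

The ensemble of Moshe, Neuberger and Shapiro is solvable because its preferred basis is averaged over. We prove that its metallic bulk statistics and its edge transition survive without the average. For the critical power-law band matrix this gives energy-averaged GUE statistics whenever the bandwidth diverges, however slowly. For all bandwidths above a power of $\log N$ it gives the limit law of the largest eigenvalues: Poisson, finite temperature Airy, or Airy.

&nbsp;

Random matrices with independent entries whose variance decays away from the diagonal are standard models of localization. They single out a basis, and this makes them hard to solve. Moshe, Neuberger and Shapiro (MNS)$^{[1]}$ averaged over the preferred basis and obtained a $U(N)$ invariant ensemble whose levels are trapped free fermions at finite temperature. Its bulk and edge limits are by now well understood$^{[2-4]}$. MNS also suggested that models which break the invariance explicitly, such as that of Ref. [5], might share the statistics of invariant ones.

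Without the average, and with equally spaced phases, the MNS weight is the periodic critical power-law band matrix$^{[6]}$, whose variances decay as $|j-k|^{-2}$. Kravtsov and Muttalib$^{[7]}$ argued on physical grounds that the two models have the same two-level function at large bandwidth. In the bulk, the best rigorous result we know is that of Fan, Yang and Yin$^{[8]}$. They prove delocalization and GUE statistics for a wide class of power laws, and at this decay exponent they need a bandwidth of at least $N^\delta$, $\delta>0$.

At the edge, Liu and Zou$^{[9]}$, extending Sodin's method$^{[10]}$, obtain the Tracy–Widom law for wide bands. They also find a transition, described by series of diagrams, for variances decaying faster than $|j-k|^{-2}$. Their scaling places the transition of the critical matrix at bandwidth $N^{2/3}$. To our knowledge its edge statistics at and below this bandwidth have not been determined.

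In this letter we compare the fixed-basis model directly with the solvable one. The comparison is possible because the phases in the averaged ensemble are nearly equally spaced. In the bulk, fixing them costs little entropy per level. At the edge, fixing them is a perturbation that can be amplified many times without appreciably raising the norm of the matrix, and convexity then forces its effect on the top levels to be negligible.

For a fixed unitary $U$ with eigenvalues $e^{i\theta_j}$, $0\le\theta_1\le\dots\le\theta_N<2\pi$, the MNS weight of a hermitian $N\times N$ matrix $H$ is
$$
\exp\big(-\mathrm{Tr}H^2-b\,\mathrm{Tr}[U,H][U,H]^\dagger\big). \tag{1}
$$
We write $\mathbb E_U$ for the normalized average at fixed $U$. We write $\mathbb E_{\rm inv}$ for the invariant ensemble, in which (1) is a joint weight for $H$ and $U$, with Haar measure $dU$.

Define $\epsilon>0$ by $4b\sinh^2(\epsilon/2)=1$, and put $q=e^{-\epsilon}$ and $A=N\epsilon$. The parameter $A\simeq N/\sqrt b$ is the one that MNS identify with the conductance. We assume $2\le A\le N$. In the eigenbasis of $U$ the matrix $X=[2\coth(\epsilon/2)/N]^{1/2}H$ has the form
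$$
X_{jk}=\sqrt{S_{jk}}\;\xi_{jk},\qquad S_{jk}=\frac{p_\epsilon(\theta_j-\theta_k)}{N},\qquad
p_\tau(\theta)=\frac{\sinh\tau}{\cosh\tau-\cos\theta}=\sum_{m\in\mathbb Z}e^{-\tau|m|+im\theta}, \tag{2}
$$
where $\xi$ is a GUE matrix with entries of unit variance. Let $x_1\ge\dots\ge x_N$ be the eigenvalues of $X$. The choice $\theta_j=2\pi (j-1)/N$ gives the critical band matrix,
$$
S_{jk}\propto\Big[1+\Big(\frac{N}{\pi B}\sin\frac{\pi(j-k)}{N}\Big)^2\Big]^{-1},\qquad B=\frac{N}{2\pi\sqrt b}\simeq\frac{A}{2\pi}.
$$

For a general $U$ and an arc $I$, let $D_U(I)$ be the number of $\theta_j$ in $I$ minus $N|I|/2\pi$. The band matrix has $|D_U(I)|\le1$. Below, $C$ denotes constants independent of $N$, $A$, $U$ and the discrepancy bound $L$.

To probe the bulk, fix a compact interval $J\subset(-2,2)$ and a compactly supported measurable function $h$ with values in $[0,1]$. With $\rho(E)=\sqrt{4-E^2}/2\pi$, put
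$$
\Phi=\frac1{|J|}\int_J dE\,\prod_k\big[1-h_E(x_k)\big],\qquad h_E(x)=h\big(N\rho(E)(x-E)\big). \tag{3}
$$
This is the generating functional of the unfolded levels, averaged over energy. Its mean $\bar\Phi$ for the GUE matrix $\xi/\sqrt N$ converges to the generating functional of the sine process$^{[11]}$.

**Result 1 (bulk).** *If $|D_U(I)|\le L$ for all arcs, then for all $2\le A\le N$*
$$
\mathbb E_U|\Phi-\bar\Phi|\le C\sqrt{\frac{L^2+\log A}{A}}\,, \tag{4}
$$
*where $C$ depends only on $h$ and $J$.*

The band matrix therefore has energy-averaged GUE statistics, in probability, whenever $b=o(N^2)$. This is the whole metallic range that MNS found for the averaged ensemble. At fixed bandwidth, (4) bounds the departure from the GUE uniformly in $N$.

**Result 2 (edge).** *Let $N\to\infty$. Suppose that for all arcs*
$$
|D_U(I)|\le L\sqrt{1+|I|/\epsilon}\,,\qquad\text{where } L\ge\log N\text{ and }\frac{A}{L^{16}\log^3N}\to\infty. \tag{5}
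$$

*(a) If $A/N^{2/3}\to c\in(0,\infty]$, the points $t_k=N^{2/3}(x_k-2)$ converge to the determinantal process with kernel*
$$
K_c(t,t')=\int_{-\infty}^{\infty}\frac{\mathrm{Ai}(t-r)\,\mathrm{Ai}(t'-r)}{1+e^{cr}}\,dr , \tag{6}
$$
*and $\mathrm{Prob}(t_1\le t)\to\det(1-K_c)_{L^2(t,\infty)}$. For $c=\infty$, (6) is the Airy kernel.*

*(b) If $A/N^{2/3}\to0$, the points*
$$
t_k=A(x_k-2)-\ell,\qquad \ell=\log\frac{N}{\sqrt{4\pi A^3}}\,, \tag{7}
$$
*converge to the Poisson process of intensity $e^{-t}dt$, and $\mathrm{Prob}(t_1\le t)\to\exp(-e^{-t})$.*

Here convergence means convergence of $\mathbb E_U\prod_k[1-h(t_k)]$ for every continuous $h$ with values in $[0,1]$ that vanishes on a left half-line and is constant on a right half-line. This implies the statements about $t_1$.

For the band matrix, (5) only requires $A\gg\log^{19}N$. For finite $c$, the determinant in (a) is the one that solves the KPZ equation with narrow wedge initial data at a finite time$^{[3,12]}$.

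&nbsp;

Both proofs start from the two marginals of the invariant ensemble. Given an $n$-dimensional space $\mathcal V$ of continuous functions with orthonormal basis $\psi_i$, call the $n$ points with joint density $|\det\psi_i(y_j)|^2/n!$ the Slater process of $\mathcal V$. We use three standard facts$^{[13]}$.

(i) For $0\le h\le1$, the mean of $\prod_j[1-h(y_j)]$ is $F_h(\mathcal V)=\det(1-\sqrt h\,\Pi_{\mathcal V}\sqrt h)$, where $\Pi_{\mathcal V}$ projects on $\mathcal V$.

(ii) The number of points in any set is distributed as a sum of independent Bernoulli variables.

(iii) List the points in uniformly random order. Given the first $i$, the others form the Slater process of the $(n-i)$-dimensional subspace of functions vanishing at those $i$ points.

Draw a partition $\lambda$ with at most $N$ parts with probability $q^{|\lambda|}/Z(\epsilon)$, where
$$
Z(\epsilon)=\prod_{m=1}^N(1-q^m)^{-1}\le e^{\pi^2/6\epsilon}=e^{\pi^2N/6A}, \tag{8}
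$$
and let $\Omega_\lambda=\{\lambda_i+N-i\}_{i=1}^N$. Let $\varphi_k$ be the normalized eigenfunction of $-\partial_y^2+y^2/4$ with eigenvalue $k+\frac12$. The solution of MNS$^{[1,4]}$ states that in the invariant ensemble the points $y_k=\sqrt N x_k$ are distributed as the Slater process of $\{\varphi_k: k\in\Omega_\lambda\}$, with $\lambda$ drawn in this way. The empty partition gives the GUE.

Integrating (1) over $H$ instead gives the circular gas of Refs. [1,14]. By the Cauchy identity for the Schur functions $s_\lambda$, its density with respect to $dU$ is
$$
\frac1Z\prod_{j,k}\frac1{1-qe^{i(\theta_j-\theta_k)}}=\frac1Z\sum_\lambda q^{|\lambda|}|s_\lambda(U)|^2\ \ge\ \frac1Z . \tag{9}
$$
Under the probability measure $|s_\lambda|^2dU$ the angles form the Slater process of $\{e^{ik\theta}:k\in\Omega_\lambda\}$. The empty partition gives Haar measure.

In this process $D_U(I)$ has mean zero and variance $\sum_m|c_m|^2\,\#\{k\in\Omega_\lambda:k+m\notin\Omega_\lambda\}$. Here $c_m$ are the Fourier coefficients of the indicator of $I$, so $|c_m|\le\min(|I|,1/|m|)$. The sets $\Omega_\lambda$ and $\Omega_\lambda+m$ lie in a common interval of $N+\lambda_1+|m|$ integers, so the cardinality is at most $\min(|m|,N)+\lambda_1$. Summing over $m$, and then using (ii) and Bernstein's inequality, we get
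$$
\mathrm{Var}\,D_U(I)\le C\big[\log(2+N|I|)+\lambda_1|I|\big],\qquad
\mathrm{Prob}\big(|D_U(I)|\ge u\big)\le2\exp\Big(-\frac{u^2}{2\,\mathrm{Var}\,D_U(I)+u}\Big). \tag{10}
$$

Deleting the first row of $\lambda$ shows that $\mathrm{Prob}(\lambda_1=m)\le q^m$. Hence $\lambda_1\le2\epsilon^{-1}\log N$ with probability $1-O(1/N)$. Apply (10) to the $O(N^2)$ arcs with endpoints in $2\pi\mathbb Z/N$, and enclose every other arc between two of these. It follows that a matrix drawn from (9), or from Haar measure, obeys the arc bound in (5) with $L=C\log N$, with probability $1-O(1/N)$.

&nbsp;

*We now prove Result 1.* The first step is an exponential bound in the invariant ensemble. If $\mathcal V$ is obtained from $\mathcal V'$ by adding an orthogonal unit vector $\psi$, then
$$
0\le F_h(\mathcal V')-F_h(\mathcal V)\le\int h|\psi|^2 . \tag{11}
$$
To see this, let $Q=1-\sqrt h\,\Pi_{\mathcal V'}\sqrt h$, restricted to the finite-dimensional space $\sqrt h\,\mathcal V$, and let $v=\sqrt h\,\psi$. The difference equals $v^\dagger\,\mathrm{adj}(Q)\,v$, and $0\le\mathrm{adj}(Q)\le1$ because $0\le Q\le1$.

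There is a constant $\kappa$, depending only on $h$ and $J$, such that $|J|^{-1}\int_Jh_E(x)\,dE\le\kappa/N$ for all $x$. By (11), adding one orbital therefore lowers the mean of $\Phi$ by at most $\kappa/N$.

Fix $\lambda$ and reveal the levels one at a time, in random order, as $x'_1,x'_2,\dots$ (compare the martingale of Pemantle and Peres$^{[15]}$). By (i) and (iii), the conditional mean of $\Phi$ after $i$ steps is
$$
\frac1{|J|}\int_JdE\ F_{h_E}(\mathcal V_i)\prod_{l\le i}\big[1-h_E(x'_l)\big],
$$
where $\mathcal V_{i+1}\subset\mathcal V_i$ has codimension one. In each step the smaller space raises this quantity by at most $\kappa/N$, and the new factor lowers it by at most $\kappa/N$. The Azuma–Hoeffding inequality gives, for real $u$,
$$
\mathbb E_\lambda\, e^{u(\Phi-\mathbb E_\lambda\Phi)}\le e^{u^2\kappa^2/2N}.
$$

Let $\nu$ be the number of elements of $\Omega_\lambda$ outside the Fermi sea $\Omega_\emptyset$. Comparing both sets with their intersection gives $|\mathbb E_\lambda\Phi-\bar\Phi|\le\kappa\nu/N$. Exciting $\nu$ fermions costs an energy $|\lambda|\ge\nu^2$, so
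$$
\frac{u\kappa\nu}{N}\le\frac{\epsilon|\lambda|}{2}+\frac{u^2\kappa^2}{2AN}.
$$
The mean of $e^{\epsilon|\lambda|/2}$ is at most $Z(\epsilon/2)$. Hence, for $u>0$,
$$
\mathbb E_{\rm inv}\,e^{u|\Phi-\bar\Phi|}\le2\exp\Big(\frac{u^2\kappa^2}{N}+\frac{\pi^2N}{3A}\Big). \tag{12}
$$

The second step transfers (12) to a fixed $U$. Let $\mathcal H(U,V)$ be the relative entropy of the Gaussian matrix (2) built from $U$ with respect to the one built from another unitary $V$. The entropy inequality reads
$$
u\,\mathbb E_U|\Phi-\bar\Phi|\le\mathcal H(U,V)+\log\mathbb E_V\,e^{u|\Phi-\bar\Phi|}.
$$
Average it over $V$ with Haar measure and use the concavity of the logarithm. By (9), $\int dV\,\mathbb E_Vf\le Z\,\mathbb E_{\rm inv}f$ for any nonnegative function $f$ of the levels. With (8) and (12) we obtain
$$
u\,\mathbb E_U|\Phi-\bar\Phi|\le\int dV\,\mathcal H(U,V)+\frac{u^2\kappa^2}{N}+\frac{CN}{A}. \tag{13}
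$$

It remains to bound the entropy. We may assume $L^2\le A/100$, since otherwise (4) is trivial. Extend the angles by $\theta_{j+N}=\theta_j+2\pi$. For $1\le m\le N/2$ put $Y=N(\theta_{j+m}-\theta_j)/2\pi$, let $Y'$ be the same quantity for $V$, and let $\Delta=|Y-Y'|$. Counting the angles in the closed and in the open arc from $\theta_j$ to $\theta_{j+m}$ gives $|Y-m|\le L$.

The entry $(j,j+m)$ contributes $w^2-1-2\log w$ to $\mathcal H$, where
$$
w=\frac{|1-qe^{2\pi iY'/N}|}{|1-qe^{2\pi iY/N}|}.
$$
The denominator is at least $(A+m)/CN$, the numerator is at least $A/CN$, and they differ by at most $2\pi\Delta/N$. Therefore
$$
w^2-1-2\log w\le(w-1)^2\Big(1+\frac2w\Big)\le\frac{C\Delta^2}{(A+m)^2}\Big(1+\frac\Delta A\Big). \tag{14}
$$

To control $Y'$, measure angles in units of $2\pi/N$ and suppose that the $j$-th angle of $V$ lies in $[i,i+1)$. Let $a\ge2$. If $Y'>m+a$, the arc $[i+1,i+m+a]$ contains fewer than $m$ angles. If $Y'<m-a$, the arc $[i,i+1+m-a]$ contains more than $m$. Either event is a deviation $|D_V|\ge a-1$ on an arc determined by $i$. The number of angles in $[i,i+1)$ has second moment at most 2. Summing over $j$ and using the Cauchy–Schwarz inequality and (10) with $\lambda_1=0$, we find
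$$
\frac1N\sum_j\mathrm{Prob}\big(|Y'-m|>a\big)\le C\exp\Big(-\frac{a}{C\sqrt{\log(2+m)}}\Big).
$$
So for $n=2,3$ the mean of $\Delta^n$ over $V$ and $j$ is at most $C[L^n+\log^{n/2}(2+m)]$. Summing (14) over $j$ and $m$ gives
$$
\int dV\,\mathcal H(U,V)\le CN\,\frac{L^2+\log A}{A}. \tag{15}
$$
Insert (15) in (13) and take $u=N[(L^2+\log A)/A]^{1/2}$. This proves (4). $\square$

&nbsp;

*We turn to Result 2.* Put
$$
\omega=\Big(\frac{\log^3N}{A}\Big)^{1/16},\qquad s=\frac{\omega^3A}{L}.
$$
By (5), $L\omega\to0$. Hence $\omega\to0$, $L/A\to0$ and $s\to\infty$. Let $X^0$ be the band matrix, with variances $S^0_{jk}$, built from the same $\xi$ as $X$. We shall show that with probability at least $1-2N^{-2}$
$$
\|X^0\pm s(X-X^0)\|\le\Lambda,\qquad\Lambda=2+C\omega^4 . \tag{16}
$$
These two bounds imply $\pm(X-X^0)\le(\Lambda-X^0)/s$ as operators, that is,
$$
(1-s^{-1})(\Lambda-X^0)\le\Lambda-X\le(1+s^{-1})(\Lambda-X^0). \tag{17}
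$$
By the min-max principle the same inequalities hold between $\Lambda-x_k$ and $\Lambda-x_k^0$ for every $k$. The error $\omega^4$ in (16) is far larger than the edge fluctuations, but in (17) it is divided by $s$.

To prove (16) we use a theorem of Bandeira, Boedihardjo and van Handel, together with Lehner's formula (Ref. [16], Corollary 2.2 and Lemma 2.4, with a diagonal test matrix). Consider a matrix $\sqrt{T_{jk}}\,\xi_{jk}$ with $T$ symmetric and nonnegative. For any numbers $z_j>0$, with probability at least $1-N^{-2}$, its norm is at most
$$
\max_j\Big(\frac1{z_j}+\sum_kT_{jk}z_k\Big)+C\Big(\max_{j,k}T_{jk}\cdot\max_j\sum_kT_{jk}\Big)^{1/4}(\log N)^{3/4}. \tag{18}
$$
We need to choose the $z_j$ so as to absorb the fluctuations of the row sums.

For $|\theta|\le\pi$, $\epsilon\le1$ and all $\tau>0$, the explicit form of $p_\tau$ gives
$$
p_\epsilon(\theta)\le\frac{C\epsilon}{(\epsilon+|\theta|)^2},\qquad
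\frac{|p_\epsilon'(\theta)|}{p_\epsilon(\theta)}\le\frac{C}{\epsilon+|\theta|},\qquad
|p_\tau'(\theta)|\le\frac{C\tau}{(\tau+|\theta|)^3}. \tag{19}
$$
With $Y$ and $m$ as before, (5) gives $|Y-m|\le L(1+2\pi Y/A)$, and so $|Y-m|\le C(L/A)(A+m)$. The second bound in (19) then yields
$$
S_{jk}=S^0_{jk}(1+g_{jk})^2,\qquad|g_{jk}|\le CL/A=C\omega^3/s. \tag{20}
$$

For a smooth periodic $f$ and any $\theta_0$, integration by parts and (5) give
$$
\Big|\frac1N\sum_kf(\theta_k)-\int f\,\frac{d\theta}{2\pi}\Big|\le\frac LN\int_{-\pi}^{\pi}|f'(\theta_0+\theta)|\sqrt{1+|\theta|/\epsilon}\;d\theta . \tag{21}
$$
For real $n\ge\frac12$ define
$$
d_n(\theta)=\frac1N\sum_kp_{n\epsilon}(\theta-\theta_k)-1 .
$$
Convolution with $p_\tau$, with respect to $d\theta/2\pi$, turns $d_n$ into $d_{n+\tau/\epsilon}$. From (21) and the last bound in (19) we get the first of the estimates
$$
|d_n|\le\frac{CL}{A\sqrt n}\quad(n\ge\tfrac12),\qquad\epsilon|d_n'|\le\frac{CL}{A\sqrt n}\quad(n\ge1). \tag{22}
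$$
The second follows from the first by writing $d_n'=p'_{\epsilon/2}*d_{n-1/2}$.

Let $\sigma=\pm s$. The matrix $X^0+\sigma(X-X^0)$ has variances
$$
T_{jk}=S^0_{jk}(1+\sigma g_{jk})^2=S^0_{jk}+\sigma(S_{jk}-S^0_{jk})+(\sigma^2-\sigma)g_{jk}^2S^0_{jk}.
$$
The rows of $S$ sum to $1+d_1(\theta_j)$, and those of $S^0$ sum to $\coth(A/2)$. Since $se^{-A}\le Ae^{-A}=O(\omega^4)$, Eq. (20) gives
$$
\sum_kT_{jk}=1+\sigma d_1(\theta_j)+O(\omega^4),\qquad T_{jk}=S_{jk}\big(1+O(\omega^3)\big). \tag{23}
$$

We choose
$$
z_j=1+\phi(\theta_j),\qquad\phi=\sigma\sum_{n=1}^Md_n,\qquad M=\lceil\omega^{-2}\rceil .
$$
By (22), $|\phi|+\epsilon|\phi'|\le C\omega^2$. The sum telescopes under convolution:
$$
p_\epsilon*\phi=\phi-\sigma d_1+\sigma d_{M+1}=\phi-\sigma d_1+O(\omega^4).
$$
Apply (21) to $f(\theta)=p_\epsilon(\theta_j-\theta)\phi(\theta)$ with $\theta_0=\theta_j$. Since $|f'|\le C\omega^2p_\epsilon(\theta_j-\theta)/\epsilon$, the error is $O(\omega^2L/A)=O(\omega^5)$. Using also the second part of (23), we get
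$$
\sum_kT_{jk}\phi(\theta_k)=\phi(\theta_j)-\sigma d_1(\theta_j)+O(\omega^4). \tag{24}
$$

Now add (24), the first part of (23), and $1/z_j=1-\phi(\theta_j)+O(\omega^4)$. The terms in $\phi$ and $d_1$ cancel, so the first term of (18) is $2+O(\omega^4)$. As $T_{jk}\le C/A$ and the row sums are bounded, the second term is also $O(\omega^4)$. This proves (16), and with it (17).

Next draw $V$ from (9), independently of $\xi$, and build the matrix (2) from $V$ and the same $\xi$. Its levels $x_k(V)$ have the law of the invariant ensemble. We saw that $V$ obeys the arc bound in (5) with $L=C\log N$, with probability tending to one. After multiplying $L$ by a constant, (17) therefore holds for both $U$ and $V$, with a common $X^0$. On this event
$$
|x_k(U)-x_k(V)|\le\frac{C\omega^4}{s}=\frac{CL\omega}{A}=o(1/A) \tag{25}
$$
for every $k$ for which either level exceeds $2-\omega^4$.

Since $\omega^4\gg\max(1/A,N^{-2/3})$, this covers all levels with $t_k$ above any fixed $t_0$. In both (a) and (b) they move by $o(1)$ in the variable $t$. The limit processes have finitely many points above $t_0$, and our test functions are uniformly continuous. It is therefore enough to prove Result 2 for the invariant ensemble.

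&nbsp;

For that ensemble such limits are due to Johansson, to Dean, Le Doussal, Majumdar and Schehr, and to Liechty and Wang$^{[2-4]}$. We need them at fixed particle number throughout the range (5), so we include a short derivation.

In the grand canonical ensemble the orbitals are occupied independently, with probabilities $n_k=[1+e^{\epsilon(k+1/2-\mu)}]^{-1}$. The mean of $\prod[1-h]$ is then$^{[2]}$
$$
G(\mu)=\det(1-\sqrt h\,K\sqrt h),\qquad K(y,y')=\sum_kn_k\varphi_k(y)\varphi_k(y').
$$
Conditioning on the particle number gives the canonical ensemble. By Efron's theorem$^{[17]}$, independent Bernoulli variables conditioned on their sum are stochastically increasing in that sum; infinitely many orbitals are handled by truncation. With (11), this shows that the canonical mean of $\prod[1-h]$ decreases with the particle number.

The particle number has mean $\mu+O(1)$ and variance $O(1/\epsilon)$. Take $\delta=N^{1/4}$ in case (a) and $\delta=\epsilon^{-3/4}$ in case (b). Then $\epsilon\delta^2\to\infty$, and Chebyshev's inequality gives
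$$
G(N+\delta)-o(1)\le\mathbb E_{\rm inv}\prod_k[1-h(t_k)]\le G(N-\delta)+o(1). \tag{26}
$$
We evaluate $G$ at $\mu=N\pm\delta$ with Mehler's formula,
$$
\sum_ke^{-\tau(k+1/2-\mu)}\varphi_k(y)^2=\frac{1}{\sqrt{4\pi\sinh\tau}}\exp\Big(\tau\mu-\frac{y^2}{2}\tanh\frac\tau2\Big). \tag{27}
$$

In case (a) put $y=2\sqrt N+N^{-1/6}t$ and $r_k=N^{-1/3}(k+\frac12-\mu)$. The Plancherel–Rotach asymptotics$^{[11]}$ give $N^{1/12}\varphi_k(y)=\mathrm{Ai}(t-r_k)+o(1)$, uniformly for bounded $t$ and $r_k$. So the terms of $N^{-1/6}K$ with $|r_k|\le R$ form a Riemann sum for the corresponding part of (6).

To bound the other terms, fix $0<\gamma<c/2$. For large $N$ we have $n_k\le e^{-\gamma|r_k|}e^{-\gamma r_k}$. Eq. (27) with $\tau=\gamma N^{-1/3}$ gives, for $t\ge t_0$,
$$
N^{-1/6}\sum_ke^{-\gamma r_k}\varphi_k(y)^2\le C_{\gamma,t_0}\,e^{-\gamma t/2}.
$$
By the Cauchy–Schwarz inequality the terms with $|r_k|>R$ therefore contribute $O(e^{-\gamma R})$. The rescaled kernel thus converges pointwise to $K_c$, and its diagonal has an integrable bound on $[t_0,\infty)$. Hadamard's inequality for positive matrices justifies taking the limit term by term in the Fredholm series. This proves (a).

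In case (b) we have $A\epsilon^2\to0$, $\epsilon\delta\to0$, $\ell\to\infty$ and $\ell^2/A\to0$. For $j=1,2$ let $K^{(j)}$ be the kernel obtained from $K$ by replacing $n_k$ with $e^{-j\epsilon(k+1/2-\mu)}$. As operators,
$$
K^{(1)}-K^{(2)}\le K\le K^{(1)},\qquad K^2\le K^{(2)}.
$$
For $y=\sqrt N\,[2+(\ell+t)/A]$ we have
$$
\frac{y^2}2\tanh\frac{j\epsilon}2=j\Big[A+\ell+t+\frac{(\ell+t)^2}{4A}\Big]\big(1-O(\epsilon^2)\big).
$$
By (27), the diagonal of $K^{(j)}$, as a density in $t$, equals
$$
(1+o(1))\,j^{-1/2}\,e^{(1-j)\ell-jt},
$$
and for $t\ge t_0$ it is at most $C_{t_0}e^{(1-j)\ell-t/2}$. Hence $\mathrm{Tr}\sqrt hK\sqrt h\to\int h(t)e^{-t}dt$ and $\mathrm{Tr}(\sqrt hK\sqrt h)^2\to0$. It follows that $G\to\exp(-\int h(t)e^{-t}dt)$, the generating functional of the Poisson process. This proves (b) and completes the proof of Result 2. $\square$

&nbsp;

Some questions are left open. Result 1 is averaged over energy. At fixed $A$ it bounds the distance from the GUE, but it does not show that the band matrix has exactly the intermediate bulk statistics of MNS. The insulating range $A\to0$ is not treated, and we do not expect the power of the logarithm in (5) to be optimal. Both arguments use the complex Gaussian weight (1), because this is what makes the averaged model solvable.

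To summarize, the free fermion solution of the MNS ensemble also describes matrices with independent entries in a fixed basis, provided the phases of $U$ are evenly distributed. In the bulk, the critical band matrix has energy-averaged GUE statistics as soon as its bandwidth diverges. At the edge, its largest eigenvalue passes from the Gumbel law to the Tracy–Widom law at bandwidth $N^{2/3}$, through the explicit family $\det(1-K_c)$.

**References**

1. M. Moshe, H. Neuberger and B. Shapiro, Phys. Rev. Lett. **73**, 1497 (1994).
2. K. Johansson, Probab. Theory Relat. Fields **138**, 75 (2007).
3. D.S. Dean, P. Le Doussal, S.N. Majumdar and G. Schehr, Phys. Rev. Lett. **114**, 110402 (2015); arXiv:1609.04366.
4. K. Liechty and D. Wang, arXiv:1706.06653.
5. J.-L. Pichard and B. Shapiro, J. Phys. I France **4**, 623 (1994).
6. A.D. Mirlin, Y.V. Fyodorov, F.-M. Dittes, J. Quezada and T.H. Seligman, Phys. Rev. E **54**, 3221 (1996); F. Evers and A.D. Mirlin, Rev. Mod. Phys. **80**, 1355 (2008).
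7. V.E. Kravtsov and K.A. Muttalib, Phys. Rev. Lett. **79**, 1913 (1997).
8. J. Fan, F. Yang and J. Yin, arXiv:2604.12248.
9. D.-Z. Liu and G. Zou, arXiv:2401.00492; arXiv:2508.17838; arXiv:2604.20215.
10. S. Sodin, Ann. Math. **172**, 2223 (2010).
11. G.W. Anderson, A. Guionnet and O. Zeitouni, "An Introduction to Random Matrices" (Cambridge University Press, 2010), Chapter 3.
12. G. Amir, I. Corwin and J. Quastel, Comm. Pure Appl. Math. **64**, 466 (2011).
13. J.B. Hough, M. Krishnapur, Y. Peres and B. Virág, Probab. Surveys **3**, 206 (2006).
14. M. Gaudin, Nucl. Phys. **85**, 545 (1966).
15. R. Pemantle and Y. Peres, Combin. Probab. Comput. **23**, 140 (2014).
16. A.S. Bandeira, M.T. Boedihardjo and R. van Handel, Invent. Math. **234**, 419 (2023), arXiv:2108.06312; F. Lehner, Amer. J. Math. **121**, 453 (1999).
17. B. Efron, Ann. Math. Statist. **36**, 272 (1965).
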